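\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SoS}{\mathsf{SoS}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Planted Clique and Equivalent Operators:\\ A Tight Sum-of-Squares Lower Bound at Every Constant Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
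We prove that, for every fixed $d$, the degree $2d$ sum-of-squares relaxation of the maximum clique problem on $G(n,1/2)$ has value at least $c_d\sqrt n$ with high probability. This matches the spectral upper bound up to the constant, so no constant level of the hierarchy refutes cliques of size $o(\sqrt n)$. The bound of Barak, Hopkins, Kelner, Kothari, Moitra, and Potechin (2016) is smaller by a factor $\exp(C\sqrt{d\log n})$. Our pseudo-expectation is a sum over graphs of bounded treewidth. We prove positivity of its middle factor by passing to an equivalent deterministic operator on a Fock space, where it splits into a creation part, a positive bounded function of bosonic fields, and an annihilation part. The remaining errors are controlled by an a priori estimate valid for all sum-of-squares certificates.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{planted clique} problem~\cite{Jer,Kuc} asks to detect a clique of size $k$ hidden in a random graph $G\sim G(n,1/2)$. The largest clique of $G$ itself has about $2\log_2n$ vertices, but polynomial-time algorithms are known only for $k=\Omega(\sqrt n)$~\cite{AKS}. The conjecture that none exists for $k=o(\sqrt n)$ is a basic assumption of average-case complexity.

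Much of the evidence for it concerns the \emph{sum-of-squares} (SoS) hierarchy. Call a real function $y$ on the subsets of $[n]$ of size at most $2d$ \emph{admissible} if it vanishes on every set that is not a clique of $G$. The degree $2d$ relaxation of the clique number is
\[
\SoS_{2d}(G)=\max\Big\{\sum_{i=1}^n y(\{i\}) : y\text{ admissible},\ y(\emptyset)=1,\ [y(A\cup B)]_{|A|,|B|\le d}\succeq0\Big\}.
\]
For $d=1$ this is a Lov\'asz theta function, which is of order $\sqrt n$~\cite{Juh}. The value is nonincreasing in $d$. Following the first lower bounds for higher degrees~\cite{MPW,DM}, the two results below were obtained.

\begin{theorem}[Degree four~\cite{HKPRS}]
With high probability, $\SoS_4(G)\ge\sqrt n/(\log n)^{C}$.
\end{theorem}

\begin{theorem}[General degree~\cite{BHKKMP}]\label{thm:old}
For fixed $d$, with high probability, $\SoS_{2d}(G)\ge\sqrt n\,\exp(-C\sqrt{d\log n})$.
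\end{theorem}

Neither bound reaches the conjectured threshold. They leave open the possibility that a constant degree refutes cliques of size $\sqrt n/\log n$.

There are two obstacles to closing the gap. First, at $k=c\sqrt n$ the \emph{pseudo-calibration} of~\cite{BHKKMP} is a series whose terms on $v$ vertices have total variance about $c^{2v}2^{\binom v2}/v!$. This grows once $v\gg\log(1/c)$, while the series must be continued to $v\approx d\log n/\log(1/c)$. Balancing these requirements gives the loss in Theorem~\ref{thm:old}. Second, the moment matrix contains diagonal matrices with approximately Gaussian entries of size $c$. Their norms are of order $c\sqrt{\log n}$, so they are not small perturbations when $c$ is constant. Our goal is to remove both obstacles.

\subsection{Main results}

\begin{theorem}[Tight bound at constant degree]\label{thm:main}
For every $d\ge1$ there is $c_d>0$ such that, with high probability,
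\[
\SoS_{2d}(G)\ge c_d\sqrt n .
\]
\end{theorem}

Thus $\SoS_{2d}(G)=\Theta_d(\sqrt n)$. Letting $d$ grow sufficiently slowly gives the refutation form of the planted clique conjecture for this hierarchy.

\begin{corollary}
If $k(n)=o(\sqrt n)$, there is $d(n)\to\infty$ such that $\SoS_{2d(n)}(G)\ge k(n)$ with high probability.
\end{corollary}

The constant $c_d$ must decay at least exponentially in $d$~\cite{FK}. We do not determine its optimal value. As in~\cite{BHKKMP}, the clique size is the objective of the relaxation; we do not impose it as a polynomial identity as in~\cite{Pang}.

\subsection{Proof techniques}

We change pseudo-calibration in two ways. We keep only graphs of bounded treewidth, so that the series converges for constant $c$. We also reweight repeated subgraphs, so that they sum to a bounded positive function of a Gaussian variable instead of its exponential. Both changes respect gluing along minimum vertex separators. The moment matrix therefore still has the form
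\begin{equation}\label{eq:outline}
\Lambda=\sum_{j=0}^d j!^{-2}L_jQ_jL_j^\top+\text{errors}.
\end{equation}

To prove $Q_j\succeq0$ we use the method of \emph{equivalent operators} of Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti, and Wang~\cite{BKNPW}. They regard a random matrix as a multiplication operator, separate creation from annihilation, and estimate the result on states with few particles. They treat matrices that are linear in Gaussian variables. Here $Q_j$ is a polynomial of logarithmic degree, and the particles are connected subgraphs. On states with $O(\log^2n)$ vertices, we show that its equivalent operator is
\[
\sQ=\sL\sD\sL^*+o(1),
\]
where $\sL$ is close to the identity and $\sD$ is bounded above and below on cliques. No logarithm is lost.

The errors in~\eqref{eq:outline} have small coefficients but large norms, and the treewidth cutoff prevents us from factoring them through $L_j$ again. We treat them by duality. If the theorem failed there would be an SoS certificate, and we prove that no certificate can have a large inner product with such errors.

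\subsection{Related work}

\paragraph{Relaxations of the clique number}
Feige and Krauthgamer~\cite{FK} found the order $\sqrt{n/2^r}$ for $r$ rounds of the weaker Lov\'asz--Schrijver hierarchy. Potechin and Xu~\cite{PX} recently gave sharp estimates for the theta function. For independent sets in random graphs of constant average degree, Kothari, Potechin, and Xu~\cite{KPX} proved SoS lower bounds without losses logarithmic in $n$.

\paragraph{Graph matrices}
Ribbons and their canonical factorization come from~\cite{BHKKMP} and were developed further in~\cite{PR}. General norm bounds up to logarithms appear in~\cite{AMP,BLNvH}; see~\cite[Entry~14]{Open} for the question of sharp bounds.

\paragraph{Other ingredients}
Section~\ref{sec:cert} adapts well-linked decompositions from the study of graph cuts~\cite{Chu}. It also uses weighted homomorphism counts as a source of positivity, in the spirit of~\cite{FLS}. The contraction argument in Lemma~\ref{lem:moves} is standard for sparse graph classes; see~\cite{Gaj}.

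\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces graph matrices and estimates their products. Section~\ref{sec:weights} defines the pseudo-expectation and proves~\eqref{eq:outline}. Section~\ref{sec:fock} proves $Q_j\succeq0$, and Section~\ref{sec:cert} bounds certificates. Section~\ref{sec:final} combines these results.

\subsection{Notation}

We fix $d$ and let $n\to\infty$; ``w.h.p.'' means with probability $1-o(1)$. Constants $C$ and implied constants may depend on $d$ and on a fixed treewidth bound. Unless indicated, they do not depend on the small parameters $c$ and $\kappa$ introduced later. We read $C^v$ as $C^{\max(v,1)}$.

Put $G_e=1$ if $e$ is an edge of $G$ and $G_e=-1$ otherwise, and let $\chi_E=\prod_{e\in E}G_e$. We write $V(E)$ for the set of endpoints of $E$. In a graph, $\partial P$ is the set of vertices outside $P$ with a neighbor in $P$. The diagonal projection onto indices that are cliques of $G$ is $\Pi$.

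\section{Preliminaries on ribbons and graph matrices}\label{sec:prelim}

\subsection{Treewidth and canonical factorization}

We use the following standard facts. Treewidth does not increase under taking minors or gluing along cliques. A graph with $v$ vertices and treewidth at most $w$ has at most $wv$ edges and at most $2^wv+1$ cliques, each of size at most $w+1$. There are at most $C^v$ such graphs up to isomorphism, even with vertex colors from a bounded palette, as one sees by encoding a rooted tree decomposition. Hence there are at most $C^vv!$ on a given vertex set. For a fixed set $Z$ of $z$ vertices and $0<s\le1/C$, it follows that
\begin{equation}\label{eq:count}
\sum_{\emptyset\ne P\subseteq[n]\setminus Z}\Big(\frac sn\Big)^{|P|}\#\{\text{graphs on }P\cup Z\text{ of treewidth}\le w\}\le s\,(C(z+1))^{z+1}.
\end{equation}

Our matrices are indexed by tuples of at most $d$ distinct vertices. We also treat tuples as sets.

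\begin{definition}
A \emph{ribbon} $R=(A,B,E)$ consists of two such tuples, its \emph{ends}, and a set $E\subseteq\binom{[n]}2$. It is a graph on $V(R)=A\cup B\cup V(E)$, and $v(R)=|V(R)|$. A \emph{shape} $\alpha$ is an orbit of ribbons under permutations of $[n]$. Its \emph{graph matrix} is
\[
M_\alpha=\sum_{(A,B,E)\in\alpha}n^{-v(\alpha)/2+(|A|+|B|)/4}\,\chi_E\,e_Ae_B^\top .
\]
\end{definition}

By orthogonality of characters, $\E\|M_\alpha\|_F^2\le n^d$. Markov's inequality and a union bound show that w.h.p., for all shapes of treewidth at most $w$,
\begin{equation}\label{eq:frob}
\|M_\alpha\|_F\le C^{v(\alpha)}n^d .
\end{equation}

The next definitions apply to any graph with ends $A,B$. A \emph{separator} is a vertex set meeting every path from $A$ to $B$, including paths of length zero. The graph is \emph{linked} if $B$ is a minimum separator, and \emph{middle} if both $A$ and $B$ are. It is \emph{left} if $B$ is the only minimum separator, no edge lies inside $B$, and every component remaining after deleting $B$ meets $A$. Transposition exchanges the ends. Graphs with ends $(A,S)$ and $(S,B)$ \emph{compose properly} if their vertex sets intersect exactly in $S$.

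\begin{lemma}[Canonical factorization {\cite{BHKKMP,PR}}]\label{lem:factor}
Every graph with ends $A,B$ is a proper composition of a left graph with ends $(A,S)$, a middle graph with ends $(S,T)$, and the transpose of a left graph with ends $(B,T)$. This representation is unique up to the orderings of $S$ and $T$, which are the minimum separators closest to $A$ and to $B$.
\end{lemma}

\subsection{Products of graph matrices}

A pair of ribbons $R_1=(A,S,E_1)$, $R_2=(S,B,E_2)$ produces the ribbon $R=(A,B,E_1\triangle E_2)$ in a matrix product. Put
\begin{equation}\label{eq:JYZ}
J=V(R_1)\cap V(R_2),\quad Y=(V(R_1)\cup V(R_2))\setminus V(R),\quad Z=J\setminus Y,\quad e=|Z|-|S|.
\end{equation}
We call $e$ the \emph{excess}. Every edge at a vertex of $Y$ lies in both $E_1$ and $E_2$, and $Y\subseteq J$. Comparing normalizations, the pair contributes $n^{-|Y|-e/2}$ times the term of $R$ in its own graph matrix.

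\begin{lemma}\label{lem:excess}
The set $Z$ is a separator of $R_1$. Hence $e\ge0$ if $R_1$ is linked. If $R_1$ is left and $e=0$, the pair composes properly.
\end{lemma}

\begin{proof}
Follow a path of $R_1$ from $A$ to its first vertex in $J$. If this vertex were in $Y$, it would not be in $A$, and the edge entering it would lie in $E_2$. The preceding vertex would then be in $J$. So this first vertex is in $Z$. As $S\subseteq J$, the set $Z$ separates.

If $R_1$ is left and $e=0$, then $Z=S$. A vertex of $J\setminus S$ could be reached from $A$ while avoiding $S$, contradicting the previous paragraph. Thus $J=S$.
\end{proof}

An \emph{error term of size $V$} is a matrix $\sum_\gamma b_\gamma M_\gamma+\Xi$, where the shapes $\gamma$ have treewidth at most $C$ and at most $V$ vertices, and
\[
\sum_\gamma|b_\gamma|\le C^Vn^{-1/2},\qquad\|\Xi\|_F\le C^Vn^{-4d}.
\]

\begin{lemma}[Products]\label{lem:product}
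Fix $w$. W.h.p.\ the following holds for all shapes $\rho,\beta,\sigma$ of treewidth at most $w$ and total size at most $\log^2n$, with $\rho$ and $\sigma$ linked. The pairs of positive excess contribute to $M_\rho M_\beta$ an error term $X$ of size $V=v(\rho)+v(\beta)$. Moreover, $M_\sigma X^\top$ is an error term of size $V+v(\sigma)$.
\end{lemma}

\begin{proof}
A pair is assembled from three graphs: $E_1\setminus E_2$ on $V(R_1)\setminus Y$, $E_2\setminus E_1$ on $V(R_2)\setminus Y$, and $E_1\cap E_2$ on $J$. Each has treewidth at most $w$, and any two share exactly the vertices of $Z$. So there are at most $C^VV^{3(d+e)}$ orbits of pairs of excess $e$.

Within one orbit, a given $R$ comes from at most $C^VV^{d+e}n^{|Y|}$ pairs: divide the vertices and edges of $R$ between the first two graphs, and embed the third. The pairs of excess $e$ therefore contribute a combination of shapes of treewidth at most $w+d+e$, with
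\begin{equation}\label{eq:l1}
\sum_\gamma|b_\gamma|\le C^VV^{4(d+e)}n^{-e/2}.
\end{equation}
For $e\le20d$ this is at most $C^Vn^{-e/2}$. Let $\Xi$ collect the terms with $e>20d$. Then $\E\|\Xi\|_F\le C^Vn^{-6d}$, so w.h.p.\ $\|\Xi\|_F\le C^Vn^{-5d}$ for all $\rho,\beta$ at once.

For the last assertion, apply these estimates, including the case $e=0$, to each $M_\sigma M_\gamma^\top$. Bound $M_\sigma\Xi^\top$ by~\eqref{eq:frob}.
\end{proof}

\section{Pseudo-calibration with bounded treewidth}\label{sec:weights}

By Lemma~\ref{lem:F} there is a strictly positive trigonometric polynomial
\begin{equation}\label{eq:F}
F(x)=\sum_{|l|\le2d}\phi_le^{\mathrm il\omega x}=\sum_{m\ge0}a_m\frac{x^m}{m!},\qquad a_0=\dots=a_d=1,\quad|a_m|\le1 .
\end{equation}
We fix one, depending only on $d$.

\begin{definition}[Weights]
Let $W$ be a set of at most $2d$ \emph{roots} and $E$ a set of edges. A \emph{piece} is a nonempty connected set $P\subseteq V(E)\setminus W$. Let $m(T)$ count the pieces with $\partial P=T$. These are components of the graph with $T$ deleted, so they are disjoint. Put
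\[
a(W,E)=\prod_{1\le|T|\le d}a_{m(T)}
\]
if $m(\emptyset)=0$ and $E\cup\binom W2$ has treewidth at most $3d$. Otherwise put $a(W,E)=0$. For a ribbon, $a(R)=a(A\cup B,E)$.
\end{definition}

We have $|a|\le1$, and edges inside $W$ do not affect $a(W,E)$.

\begin{lemma}[Multiplicativity]\label{lem:mult}
\leavevmode
\begin{enumerate}
\item[(a)] Let $R$ be the proper composition of $R_1=(A,Z,E_1)$ and $R_2=(Z,B,E_2)$, where $Z$ is a minimum separator of $R$. Suppose $E_1$ has no edge inside $Z$ and every component of $R_1-Z$ meets $A$. Then $a(R)=a(R_1)a(R_2)$.
\item[(b)] Let $|Z|\le d$. Let $P$ range over the components of the graph $E$ with $Z$ deleted, and let $E_P$ consist of the edges meeting $P$. Then
\[
a(Z,E)=\prod_{\emptyset\ne T\subseteq Z}a_{m(T)}\prod_Pa(Z,E_P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By Menger's theorem there are $|Z|$ disjoint paths from $A$ to $B$, each meeting $Z$ once. Contracting their final segments shows that $E_1\cup\binom{A\cup Z}2$ is a minor of $E\cup\binom{A\cup B}2$. The same argument applies to $E_2$. Conversely, the two smaller graphs can be glued along cliques to the complete graph on $A\cup Z\cup B$, which has at most $3d$ vertices. So the treewidth condition holds for $R$ exactly when it holds for both factors.

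The pieces of $R$ that avoid $Z$ are precisely the pieces of $R_1$ and of $R_2$. Write $m_1,m_2$ for their counts. Suppose some piece with boundary $T$ contains a vertex of $Z$. The path through that vertex leaves the piece on both sides, so $T$ meets both $V(R_1)\setminus Z$ and $V(R_2)\setminus Z$. Then $m_1(T)=m_2(T)=0$ and $m(T)\le|Z|\le d$, so all three factors at $T$ equal $1$.

Otherwise $m(T)=m_1(T)+m_2(T)$. If both terms were positive, then $T\subseteq Z$, and $R_1-Z$ would have a component avoiding $A$. So one term is zero. This also covers $T=\emptyset$.

(b) The treewidth condition factors by gluing along the clique on $Z$. If $T\not\subseteq Z$, all pieces with boundary $T$ lie in a single component $P$. If $T\subseteq Z$, these pieces are whole components, and $a_0=a_1=1$.
\end{proof}

Let $c>0$ be a small constant, $\lambda=c/\sqrt n$, and $D=\lceil\log_2n\rceil$. Define
\[
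y_*(W)=\sum_{E:\,|W\cup V(E)|\le D}\lambda^{|W\cup V(E)|}a(W,E)\chi_E .
\]
Summing over edges inside $W$ produces the factor $\prod_{e\subseteq W}(1+G_e)$, so $y_*$ is admissible. The sum $\sum_iy_*(\{i\})$ has mean $c\sqrt n$ and variance at most $\sum_vv^2(Cc^2)^v=O(1)$. Hence
\begin{equation}\label{eq:value}
y_*(\emptyset)=1,\qquad\sum_iy_*(\{i\})=(c+o(1))\sqrt n\quad\text{w.h.p.}
\end{equation}

For any $y$, let $\Lambda(y)$ be the matrix with entries $n^{(|A|+|B|)/4}y(A\cup B)$. With all sums restricted to shapes with at most $D$ vertices, $\Lambda(y_*)=\sum_\alpha c^{v(\alpha)}a(\alpha)M_\alpha$. We set
\[
L_j=\sum_{\sigma\text{ left},\,|B|=j}c^{v(\sigma)-j/2}a(\sigma)M_\sigma,\qquad
Q_j=\sum_{\tau\text{ middle},\,|B|=j}c^{v(\tau)-j}a(\tau)M_\tau .
\]

\begin{proposition}\label{prop:approx}
W.h.p.\ there are error terms $X_V$ of size $V$ such that
\[
\Lambda(y_*)=\sum_{j=0}^dj!^{-2}L_jQ_jL_j^\top+\sum_{V\le3D}c^{V-2d}X_V .
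\]
\end{proposition}

\begin{proof}
Expand the products. There are at most $C^V$ triples of shapes of total size $V$, each with coefficient at most $c^{V-2d}$ in absolute value. By Lemmas~\ref{lem:excess} and~\ref{lem:product}, the triples of ribbons that do not compose properly give error terms.

By Lemma~\ref{lem:factor} and two applications of Lemma~\ref{lem:mult}(a), the proper compositions with at most $D$ vertices give exactly $\Lambda(y_*)$. A shape with $v>D$ vertices receives from proper compositions a coefficient of absolute value at most $c^v\le c^v2^v/n$. These are also error terms.
\end{proof}

\section{Positivity via creation and annihilation operators}\label{sec:fock}

\subsection{Equivalent operators of graph matrices}

Fix $j\le d$. In this section matrices are indexed by $j$-element sets. The \emph{equivalent operator} $\sX$ of a random matrix $X(G)$ is multiplication by $X$ on the space of random vectors. This space has an orthonormal basis of \emph{states} $(B,H)=e_B\otimes\chi_H$. The \emph{support} of a state is $\Sigma=B\cup V(H)$. Let $\sH_p$ be the span of the states with $|\Sigma|\le p$, and let $\sX_p$ be the compression of $\sX$ to $\sH_p$.

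Suppose $X$ is a combination of ribbons with at most $v$ vertices. Each multiplication adds at most $v$ vertices to the support. Starting from the states $(B,\emptyset)$, we obtain as in~\cite{BKNPW} that
\begin{equation}\label{eq:trace}
\E\Tr(XX^\top)^q\le n^d\|\sX_p\|^{2q}\qquad\text{for }p\ge d+qv .
\end{equation}

We describe the entries of these operators by recording what is annihilated and what is created.

\begin{definition}[Moves]
Let $(B,H)$ and $(A,H')$ have supports $\Sigma$ and $\Sigma'$. A \emph{move} from the first to the second is a triple $(I,Z,I')$ satisfying the following conditions.
\begin{enumerate}
\item $I\subseteq\Sigma$, $I'\subseteq\Sigma'$, and $Z\subseteq\Sigma\setminus I=\Sigma'\setminus I'$.
\item The set $B$, and the set $E_I$ of edges of $H$ meeting $I$, lie inside $I\cup Z$.
\item The set $A$, and the set $E_{I'}$ of edges of $H'$ meeting $I'$, lie inside $I'\cup Z$.
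\item The edges $E_Z=(H\setminus E_I)\triangle(H'\setminus E_{I'})$ lie inside $Z$.
\item Each of $E_I,E_{I'},E_Z$ has treewidth at most $w$.
\end{enumerate}
\end{definition}

A ribbon $R=(A,B,H\triangle H')$ of treewidth at most $w$ determines the move
\begin{equation}\label{eq:tags}
I=\Sigma\setminus\Sigma',\qquad I'=\Sigma'\setminus\Sigma,\qquad Z=V(R)\cap\Sigma\cap\Sigma'.
\end{equation}
These sets partition $V(R)$. No edge joins $I$ to $I'$, so $Z$ is a separator of $R$. In particular, $|Z|\ge j$ if $R$ is middle.

\begin{lemma}[Sums of moves]\label{lem:moves}
Let $0<s\le1/C$ and $2\le p\le\sqrt n$. Suppose each entry of an operator on $\sH_p$ is bounded in absolute value by the sum of $(s/\sqrt n)^{|I|+|I'|}$ over the corresponding moves with $|Z|=z$. Then its norm is at most
\[
\big(p^Ce^{Cs\sqrt p}\big)^{z+1}.
\]
If only moves with $I\cap I'\ne\emptyset$ occur, the bound improves by a factor $n^{-1/2}$.
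\end{lemma}

\begin{proof}
The set $I$ is a union of components of the graph $(\Sigma,H)-Z$. Let $m$ be their number, and define $m'$ similarly for $I'$. Give a move the weight
\[
u=s^{|I|+|I'|}n^{-|I'|}p^{(m'-m)/2}.
\]
The geometric mean of the weights of a move and its reverse is $(s/\sqrt n)^{|I|+|I'|}$. By Cauchy--Schwarz, it suffices to bound the sum of $u$ over the moves out of one state.

There are at most $p^{C(z+1)}$ choices of $Z$ and $E_Z$. The sum of $s^{|I|}p^{-m/2}$ over $I$ is at most $(1+s/\sqrt p)^p\le e^{s\sqrt p}$. There are at most $2^{|I'|+z}$ choices of $A$. It remains to sum $(2s/n)^{|I'|}p^{m'/2}$ over $(I',E_{I'})$.

Start with the empty graph $\Gamma$ on $Z$ and inspect the components $P$ of $I'$ in turn. If $\partial P$ is not a clique of $\Gamma$, add one of its missing edges and call $P$ exceptional. The final $\Gamma$ is a minor of the graph $E_{I'}$ on $I'\cup Z$, so it has treewidth at most $w$. Thus there are at most $p^{C(z+1)}$ possibilities for $\Gamma$, and at most $wz$ exceptional components. By~\eqref{eq:count}, these components contribute at most $p^{C(z+1)}$.

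The remaining components form an unordered collection, and each is attached to one of at most $2^wz+1$ cliques of bounded size. Applying~\eqref{eq:count} to each clique bounds their contribution by $\exp(Cs\sqrt p\,(z+1))$. This proves the first assertion.

For the second, fix $I$ and $Z$. The sum over $(I',E_{I'},A)$ is invariant under permutations of $[n]\setminus(\Sigma\setminus I)$. In each orbit, the proportion with $I'\cap I\neq\emptyset$ is at most $|I'|p/(n-p)\le2^{|I'|+1}n^{-1/2}$. The exponential factor is absorbed by doubling $s$.
\end{proof}

\begin{corollary}\label{cor:middle}
Fix $w$. W.h.p., every middle shape $\tau$ of treewidth at most $w$ with $v\le(\log n)^{4/3}$ vertices satisfies $\|M_\tau\|\le C^vn^{o(1)}$, uniformly in $\tau$.
\end{corollary}

\begin{proof}
Split $M_\tau$ into at most $d!^2$ blocks indexed by sets. Take $q=\lceil(\log n)^{1/3}\rceil$ and $p=d+1+qv$, so that $p^Ce^{C\sqrt p}=n^{o(1)}$. By~\eqref{eq:tags}, a nonzero entry of the equivalent operator of a block equals $n^{-(|I|+|I'|)/2}n^{-(z-j)/2}$ with $z\ge j$. Apply Lemma~\ref{lem:moves} with a fixed $s$ and sum over $z$. The norm on $\sH_p$ is at most $s^{-v}n^{o(1)}$. Now use~\eqref{eq:trace}, Markov's inequality, and a union bound over the $C^v$ shapes of each size.
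\end{proof}

\subsection{Normal ordering of the middle factor}

\begin{theorem}\label{thm:Q}
If $c$ is sufficiently small in terms of $d$, then w.h.p.\ $Q_j\succeq0$ for all $j\le d$.
\end{theorem}

\begin{proof}
The entries of $Q_j$ depend only on the underlying sets, so we consider the version $Q$ indexed by sets. Toggling an edge inside an end of a ribbon preserves its size, its weight, and the property of being middle. Hence $Q=\Pi Q\Pi$. Let $\sQ$ be its equivalent operator. We compress all operators to $\sH_p$, which is invariant under $\Pi$, and choose $p$ in Step~4.

\emph{Step 1: annihilation at the ends.} Given a state $(B,H)$ and a $j$-set $Z\subseteq\Sigma$, let $I$ be the union of the components of $(\Sigma,H)-Z$ that meet $B$. Define
\[
\sL^*(B,H)=\sum_{Z:\ (Z,B,E_I)\text{ is middle}}\lambda^{|I|}a(Z\cup B,E_I)\,(Z,H\setminus E_I).
\]
The term $Z=B$ is the identity, and all other terms have $I\ne\emptyset$.

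In every term, $Z\subseteq B\cup\partial I$. Thus $(I,Z)$ can be found by exploring $H$ from $B$: each vertex reached is assigned to $I$ or to $Z$, and the exploration continues from vertices of $I$. So at most $2^{i+j}$ terms with $|I|=i$ leave a given state. By the count of graphs of bounded treewidth, at most $(Cn)^i$ such terms enter a given state. The Schur test gives, for every $p$,
\begin{equation}\label{eq:L}
\|\sL-\mathbf 1\|\le\sum_{i\ge1}\lambda^i\sqrt{2^{i+j}(Cn)^i}\le Cc .
\end{equation}

\emph{Step 2: bosons at a separator.} Fix a $j$-set $Z$. A \emph{particle} $(P,E_P)$ consists of a set $P\subseteq[n]\setminus Z$ and a nonempty set $E_P$ of edges inside $P\cup Z$, all meeting $P$, under which $P$ is connected. A graph with no edges inside $Z$ is the same as a collection of particles with disjoint sets $P$. This embeds the span of the corresponding characters isometrically in the bosonic Fock space with one mode for each particle.

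For $\emptyset\ne T\subseteq Z$, let $\ell_T$ be the creation operator of the vector
\[
\xi_T=\sum_{\partial P=T}\lambda^{|P|}a(Z,E_P)\,e_{(P,E_P)}.
\]
These vectors are orthogonal, and $\|\xi_T\|^2\le Cc^2$ by~\eqref{eq:count}. Consider
\begin{equation}\label{eq:normal}
\prod_T\ \sum_{r,s\ge0}\frac{a_{r+s}}{r!\,s!}\,\ell_T^r(\ell_T^*)^s
=\prod_T\ \sum_l\phi_l\,e^{l^2\omega^2\|\xi_T\|^2/2}\,e^{\mathrm il\omega(\ell_T+\ell_T^*)}.
\end{equation}
The identity holds for matrix elements between vectors with finitely many particles. It follows from~\eqref{eq:F} and the commutation relation $[\ell_T^*,\ell_T]=\|\xi_T\|^2$.

The factors on the right are functions of commuting self-adjoint fields. For small $c$, each of these functions takes values between $\frac12\min F$ and $2\max F$. Compress~\eqref{eq:normal} to the embedded subspace, and tensor it with multiplication by $\prod_{e\subseteq Z}(1+G_e)$ on the edges inside $Z$. Let $\sD$ be the direct sum of these operators over $Z$. There are constants $0<b_-\le b_+$, depending only on $d$, such that
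\begin{equation}\label{eq:D}
b_-\Pi\preceq\sD\preceq b_+\Pi .
\end{equation}

\emph{Step 3: comparison with $\sQ$.} A term of $\sL\sD\sL^*$ first chooses $Z$ and removes the components meeting $B$. It then removes some particles, toggles edges inside $Z$, and adds some particles. Finally it adds components meeting $A$. This is a move with $|Z|=j$, and the move determines the term. Its amplitude is at most $\lambda^{|I|+|I'|}$ in absolute value.

Suppose $I\cap I'=\emptyset$. Then $R=(A,B,H\triangle H')$ is a proper composition of middle ribbons, so it is middle. By Lemma~\ref{lem:mult}, the amplitude is exactly $\lambda^{v(R)-j}a(R)$. Here the factor $a_{m(T)}$ for $T\subseteq Z$ is the coefficient $a_{r+s}$ in~\eqref{eq:normal}.

Conversely, take an entry of $\sQ$ with $|Z|=j$ in~\eqref{eq:tags}. The components of $R-Z$ meeting $B$ lie in $I$, and those meeting $A$ lie in $I'$. By Menger's theorem, each of these two groups forms a middle ribbon with $Z$. The other components are particles. So the entry is a term of $\sL\sD\sL^*$.

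Therefore $\sQ-\sL\sD\sL^*$ consists of three kinds of moves:
\begin{enumerate}
\item[(i)] moves with $|Z|=z>j$, whose amplitudes have an extra factor $\lambda^{z-j}$;
\item[(ii)] moves with $|Z|=j$ and $I\cap I'\ne\emptyset$;
\item[(iii)] moves with $|Z|=j$ and $|I|+|I'|>D-j$.
\end{enumerate}

\emph{Step 4: return to the random matrix.} Put $\gamma=b_-/(2b_+)$, $q=\lceil d\gamma^{-1}\log n\rceil$, and $p=d+qD$. Then $\sqrt p\le C\log n$, with $C$ independent of $c$. For small $c$, the bound in Lemma~\ref{lem:moves} with $s=2c$ is at most $n^{(z+1)/(4d+8)}$. The three kinds of moves thus have norms at most
\[
\sum_{i\ge1}n^{-i/2+i/4},\qquad n^{-1/2+1/4},\qquad 2^{d-D}n^{1/4}.
\]
All three are $o(1)$. By~\eqref{eq:L} and~\eqref{eq:D}, on $\sH_p$ we have
\[
\|\Pi-\sQ/b_+\|\le1-2\gamma+Cc+o(1)\le1-\gamma .
\]
By~\eqref{eq:trace}, the random matrix $\Pi-Q/b_+$ has norm greater than $1$ with probability at most $n^d(1-\gamma)^{2q}\le n^{-d}$. Outside this event, $Q=\Pi Q\Pi$ is positive semidefinite.
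\end{proof}

\section{A priori bounds on sum-of-squares certificates}\label{sec:cert}

\begin{definition}
Let $0<k\le\sqrt n$. A \emph{certificate for $k$} is a matrix $\Phi=\sum_fff^\top$, where each vector $f$ is supported on cliques and invariant under reordering tuples, such that
\begin{equation}\label{eq:cert}
\ip{\Phi}{\Lambda(y)}=n^{-1/2}\Big(k\,y(\emptyset)-\sum_iy(\{i\})\Big)\quad\text{for all admissible }y.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:dual}
If $\SoS_{2d}(G)\le k\le\sqrt n$, there is a certificate for $k$. For large $n$, every certificate satisfies $\Tr\Phi\le n^{3d}$.
\end{lemma}

\begin{proof}
Let $y_0(W)$ count the cliques $K\supseteq W$ of size at most $d$. Then
\[
f^\top\Lambda(y_0)f=\sum_K\Big(\sum_{A\subseteq K}n^{|A|/4}f_A\Big)^2 .
\]
For $f$ as in the definition, M\"obius inversion gives $f_A^2\le2^df^\top\Lambda(y_0)f$. So $y_0/y_0(\emptyset)$ is strictly feasible on the rows and columns indexed by cliques. Semidefinite duality, followed by rescaling, gives a certificate. Substituting $y_0$ in~\eqref{eq:cert} gives $\Tr\Phi\le2^d(n+1)^{2d}$.
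\end{proof}

\begin{theorem}[Certificate bound]\label{thm:cert}
For every $w$ there is $C$ such that w.h.p., for all certificates $\Phi$ and all shapes $\beta$ of treewidth at most $w$,
\[
|\ip{\Phi}{M_\beta}|\le C^{v(\beta)}n^{1/4}.
\]
\end{theorem}

Let $\mathsf P(\theta)$ be this statement, for all $w$, with $n^\theta$ in place of $n^{1/4}$. Lemma~\ref{lem:dual} and~\eqref{eq:frob} give $\mathsf P(4d)$. We will show that $\mathsf P(\theta)$ implies $\mathsf P(\theta-\frac14)$ for $\theta\ge\frac12$. To do so, we cut an arbitrarily large shape into boundedly many parts, and test~\eqref{eq:cert} on a pseudo-expectation built from those parts.

\subsection{Networks}

A \emph{partitioned ribbon} is a ribbon $R$ with a \emph{core} $K$, where $A\cup B\subseteq K\subseteq V(R)$, and a partition of $V(R)\setminus K$ into \emph{atoms} with no edges between different atoms. The graph of an atom $P$ has vertex set $P\cup\partial P$ and contains the edges meeting $P$. The \emph{cost} of the partitioned ribbon is
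\[
h=|K|+\sum_P4^{|\partial P|}.
\]
A \emph{separation} of a graph is a pair of sets $X_1,X_2$ covering its vertices, such that each edge lies inside one of them. An atom is \emph{well-linked} if every separation of its graph satisfies
\[
|X_1\cap X_2|\ge\min\{|X_1\cap\partial P|,|X_2\cap\partial P|\}.
\]
A \emph{network} is a partitioned ribbon whose atoms are all well-linked.

\begin{lemma}\label{lem:refine}
Every partitioned ribbon can be refined to a network without increasing its cost. In particular, every ribbon carries a network of cost at most $h_0=2d+4^{2d}$.
\end{lemma}

\begin{proof}
Suppose $(X_1,X_2)$ violates the condition for $P$, and let $b=|\partial P|$. Move $X_1\cap X_2\cap P$ to the core. Replace $P$ by the nonempty sets among $P\setminus X_1$ and $P\setminus X_2$. The boundary of $P\setminus X_2$ has size at most
\[
|X_1\cap\partial P|+|X_1\cap X_2|-|X_1\cap X_2\cap\partial P|<b,
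\]
and likewise for $P\setminus X_1$. Since $2\cdot4^{b-1}+b\le4^b$, the cost does not increase. Boundaries shrink, so the process terminates. For the last claim, start with $K=A\cup B$ and at most one atom.
\end{proof}

The \emph{skeleton} of a network is the graph induced on its core, with each $\partial P$ made into a clique. A network is \emph{middle} if its skeleton is. It is \emph{left} if its skeleton is left and no atom has $\partial P\subseteq B$.

Applying Lemma~\ref{lem:factor} to the skeleton factors each network into a left network, a middle network, and a transposed left network, uniquely up to ordering $S$ and $T$. An atom goes to the left factor if its boundary contains a vertex of that factor outside $S$. The rule on the right is the same, and all other atoms go to the middle.

\begin{lemma}\label{lem:skeleton}
The ribbon of a left network is linked. The ribbon of a middle network is middle.
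\end{lemma}

\begin{proof}
A separator of the ribbon is the intersection of a separation with $A\subseteq X_1$ and $B\subseteq X_2$. Consider an atom $P$. Without loss of generality, $|X_1\cap\partial P|\le|X_1\cap X_2\cap(P\cup\partial P)|$. Replace the separation by $(X_1\setminus P,\ X_2\cup P\cup\partial P)$. Its intersection does not grow.

After doing this for each atom, every $\partial P$ lies inside one side. We obtain a separator of the skeleton that is no larger than the original separator.
\end{proof}

Now assume $\mathsf P(\theta)$ and fix $w$. We consider networks of cost at most $3N$, where $N=4h_0$, whose atoms have graphs of treewidth at most $w$. Their ribbons have treewidth at most $w+3N$. We work on the high-probability events already established for this bound, and fix any certificate $\Phi$.

Let $t=n^{-1/(8h_0)}$, so that $t^N=n^{-1/2}$. Let $\kappa>0$ be a small constant. For an orbit $\beta$ of networks with underlying shape $\bar\beta$, put
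\[
\tM_\beta=t^{h(\beta)}\kappa^{v(\beta)}(t\kappa)^{-(|A|+|B|)/2}\,m_\beta M_{\bar\beta}.
\]
Here $m_\beta$ counts the networks in $\beta$ on one ribbon, so $1\le m_\beta\le C^{v(\beta)}$. Thus $\tM_\beta$ is a sum over the networks in $\beta$, with weights that multiply under proper composition. Let $\Psi(A,B)=(t\kappa)^{(|A|+|B|)/2}\Phi(A,B)$, and define
\[
\mu=\max_{h(\beta)\le3N}|\ip{\Psi}{\tM_\beta}|,\qquad
\nu=\max_{\rho\text{ left},\ h(\rho)\le N}\ip{\Psi}{\tM_\rho\tM_\rho^\top}.
\]
We write $\delta$ for any bound of the form $C_\kappa(\log n+n^{\theta-1/2})$, where $C_\kappa$ may depend on $\kappa$. For small $\kappa$ we have two preliminary estimates.
\begin{enumerate}
\item[(E1)] If $h(\beta)>N$ or $v(\beta)>\log n$, then $|\ip{\Psi}{\tM_\beta}|\le\delta$, by $\mathsf P(\theta)$. If $v(\rho)>\log n$, then $\ip{\Psi}{\tM_\rho\tM_\rho^\top}\le\delta$, by~\eqref{eq:frob} and Lemma~\ref{lem:dual}.
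\item[(E2)] Let $\tau$ be middle, with ends of size $j$ and $O(\log n)$ vertices. If $h(\tau)>j$, then $\|\tM_\tau\|\le tn^{o(1)}=o(1)$, by Lemma~\ref{lem:skeleton} and Corollary~\ref{cor:middle}. If $h(\tau)=j$, both ends consist of all the vertices, and $\|\tM_\tau\|=1$.
\end{enumerate}

\subsection{Cancellations in products of networks}

The ribbon of a left network need not be left, so improper pairs of excess zero can occur. We show that they gain a factor $\kappa$.

\begin{lemma}\label{lem:triple}
Let $\rho,\rho'$ be left and $\tau$ middle, each of cost at most $N$ and size $O(\log n)$. The triples that do not compose properly contribute at most $C\kappa\mu+\delta$ in absolute value to $\ip{\Psi}{\tM_\rho\tM_\tau\tM_{\rho'}^\top}$.
\end{lemma}

\begin{proof}
Let $\rho$ be left with right end $S$, and let $h(\beta)\le2N$. We claim that the improper pairs of excess zero in $\tM_\rho\tM_\beta$ contribute
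\begin{equation}\label{eq:tight}
\sum_\gamma b_\gamma\tM_\gamma,\qquad\sum_\gamma|b_\gamma|\le C\kappa,\qquad h(\gamma)\le h(\rho)+h(\beta)-|S| .
\end{equation}
Use the notation~\eqref{eq:JYZ}, and let $K_1,K_2$ be the two cores. We have $|Z|=|S|$ and $i=|Y|\ge1$.

\emph{The cost does not increase.} Take $|S|$ disjoint paths from $A$ to $S$ in $R_1$. By Lemma~\ref{lem:excess}, each meets $Z$ exactly once. All its vertices after that point lie in $Y$. To see this, walk backward from $S\subseteq J$ and use that neighbors of $Y$ lie in $J$.

Give $R$ the core $((K_1\cup K_2)\setminus Y)\cup Z$. Its atoms are the nonempty sets $P\setminus J$, where $P$ is an atom of either factor. Since $|Z\setminus S|=|S\cap Y|$, the core has at most $|K_1|+|K_2|-|S|$ vertices. The boundary of $P\setminus J$ lies in $(\partial P\setminus Y)\cup(Z\cap P)$. From each vertex of $Z\cap P$, its path continues inside both factors and leaves $P$ through a vertex of $\partial P\cap Y$. These exit vertices are distinct, so the boundary has not grown. The cost is therefore as claimed.

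\emph{There are at most $C^i$ resulting orbits.} In either factor, $Y$ is a union of components left by deleting $Z$. The components of $Y$ meeting $S$, together with $Z$, are determined by an exploration from $S$ with at most $i+d$ binary choices. Only boundedly many other components contain core vertices. Each remaining component lies in one atom. Two such components in the same atom that are isomorphic over $Z$ are exchanged by an automorphism of the network.

By the count of colored graphs of bounded treewidth, each factor thus has at most $C^i$ choices of $(Y,Z)$ up to automorphism. These choices, and a bijection between the two copies of $Z$, determine the resulting orbit.

\emph{Each result comes from at most $(Cn)^i$ pairs.} There are boundedly many ways to choose $Z$ and to distribute the atoms, core vertices, and core edges between the factors. The cancelled graph on $Y\cup Z$, with each vertex colored by its roles in the two networks, has at most $C^i$ isomorphism types. Each has at most $n^i$ embeddings fixing $Z$.

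Since $v(\rho)+v(\beta)-|S|=v(R)+2i$, the weight of a pair is at most $\kappa^{2i}n^{-i}$ times the weight of its result. Finally, refine each result by Lemma~\ref{lem:refine}. This multiplies its coefficient by at most a constant, because a network has boundedly many coarsenings. Summing $(C\kappa^2)^i$ over $i\ge1$ proves~\eqref{eq:tight}.

The proper pairs give a bounded positive integer multiple of a single $\tM_\gamma$. Apply this decomposition first to $\tM_{\rho'}\tM_\tau^\top$. Then apply it to $\tM_\rho$ times the transpose of each resulting network. The terms involving~\eqref{eq:tight} contribute at most $C\kappa\mu$. By Lemma~\ref{lem:product}, Lemma~\ref{lem:dual}, and $\mathsf P(\theta)$, the terms of positive excess contribute at most $\kappa^{V-2d}C^Vn^{\theta-1/2}\le\delta$, where $V$ is the total size.
\end{proof}

\begin{corollary}\label{cor:mu}
We have $\mu\le\nu+C\kappa\mu+\delta$.
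\end{corollary}

\begin{proof}
By (E1), it suffices to consider $\beta$ with $h(\beta)\le N$ and $v(\beta)\le\log n$. Let $\rho,\tau,\rho'$ be its canonical factors. The proper part of $\tM_\rho\tM_\tau\tM_{\rho'}^\top$ is a positive integer multiple of $\tM_\beta$. By Cauchy--Schwarz and (E2), the inner product of $\Psi$ with the whole product is at most $\nu$ in absolute value. Apply Lemma~\ref{lem:triple}.
\end{proof}

\subsection{Testing a certificate}

\begin{lemma}\label{lem:nu}
W.h.p., for all certificates, $\nu\le C\kappa\mu+\delta$.
\end{lemma}

\begin{proof}
Fix a left network $\rho$ of cost at most $N$, with ends $(U,S_0)$ and core $K_0$. By (E1), assume $v(\rho)\le\log n$. Since $\Psi$ is supported on cliques, we may also assume that $\rho$ has no edge inside $U$.

\emph{Typed networks.} A \emph{typing} of a network gives each core vertex a \emph{type} in $K_0$, and each atom a \emph{name}, which is an atom of $\rho$. It also marks each vertex with type in $U$ as \emph{on} or \emph{off}. We require the following.
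\begin{enumerate}
\item The types of the endpoints of a core edge either both lie in $U$ or form an edge of $\rho$.
\item The graph of an atom is isomorphic to the graph of its name, by a map that matches the boundaries and sends each boundary vertex to its type.
\item Distinct atoms with the same boundary have distinct names.
\end{enumerate}
There are boundedly many orbits of typed networks of cost at most $N$, and each has $O(\log n)$ vertices.

Introduce a variable $\zeta_u$ for each core vertex, core edge, and atom $u$ of $\rho$, and one further variable $x$. All range over $[\frac13,\frac23]$. The \emph{weight} of a typed network is a product over its parts. A core vertex, core edge, or atom contributes the variable of its type or name, except that an edge with both types in $U$ contributes $1$. In addition, each on vertex contributes $x$ and each off vertex contributes $1-x$. Define
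\[
y(W)=\sum\text{weight}\cdot t^h\kappa^vn^{-v/2}\chi_E .
\]
The sum is over typed networks of cost at most $N$, with fixed ends of union $W$, in which every vertex of $W$ is on. It depends only on $W$. Edges inside $W$ can be toggled freely, so $y$ is admissible.

By orthogonality and a union bound, w.h.p.\ every shape $\alpha$ of treewidth at most $w+3N$ satisfies
\[
|M_\alpha(\emptyset,\emptyset)|+n^{-3/4}\sum_i|M_\alpha((i),\emptyset)|\le C^{v(\alpha)}\log n .
\]
On this event,~\eqref{eq:cert} gives $|\ip{\Phi}{\Lambda(y)}|\le\delta$, uniformly in $\rho$, $\zeta$, and $x$.

\emph{Factorization.} Let $\widetilde L_j$ be the weighted sum of typed left networks with right end of size $j$ and with all vertices of the left end on. We omit the variables of the right end from their weights. Let $\widetilde Q_j$ be the weighted sum of typed middle networks with ends of size $j$. Both sums use the normalization of $\tM$ and costs at most $N$. The inner indices are tuples with types and marks.

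Expand $\sum_jj!^{-2}\widetilde L_j\widetilde Q_j\widetilde L_j^\top$ into boundedly many products of the kind in Lemma~\ref{lem:triple}, and pair with $\Psi$. By unique factorization, the proper compositions of cost at most $N$ give exactly $\ip{\Phi}{\Lambda(y)}$. Those of larger cost are covered by (E1). Hence
\begin{equation}\label{eq:tested}
\sum_jj!^{-2}\ip{\Psi}{\widetilde L_j\widetilde Q_j\widetilde L_j^\top}\le C\kappa\mu+\delta .
\end{equation}

These matrices do not depend on the ordering of an inner index, so we may index by typed sets. Let $\Pi'$ project onto those whose vertices with types in $U$ form a clique of $G$. Toggling edges gives $\widetilde Q_j=\Pi'\widetilde Q_j\Pi'$. The networks of cost $j$ contribute a diagonal matrix. Its entries are products of vertex weights and of factors $1+G_e$ or $1+\zeta_uG_e$, so they are at least $9^{-d}3^{-d^2}$ on the range of $\Pi'$. The other networks contribute $o(1)$ in norm, by (E2). Thus $\widetilde Q_j\succeq\Pi'/C$.

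Write $\Psi=\sum_fff^\top$, with each $f$ supported on cliques and invariant under reordering. Then~\eqref{eq:tested} gives, for all $j,\zeta,x$,
\begin{equation}\label{eq:poly}
\sum_f\|\Pi'\widetilde L_j^\top f\|^2\le C\kappa\mu+\delta .
\end{equation}

\emph{Isolating $\rho$.} The vector $(\Pi'\widetilde L_j^\top f)_f$ is a polynomial of bounded degree in boundedly many variables. By interpolation, each of its coefficients also satisfies~\eqref{eq:poly}. Take $j=|S_0|$ and the inner indices whose types enumerate $S_0$. Extract the coefficient of
\[
x^{|U\setminus S_0|}\prod_u\zeta_u ,
\]
where $u$ ranges over $K_0\setminus S_0$ and over all core edges and atoms of $\rho$.

A contributing network uses each type, each core edge of $\rho$, and each name exactly once. It is therefore a copy of $\rho$, possibly with extra edges among the vertices with types in $U$. Its left end $A$ consists of some of those vertices. For such a vertex outside both ends, the two marks sum to $x+(1-x)=1$. So the exponent of $x$ forces $A$ to contain all vertices with types in $U\setminus S_0$.

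For each type in $U\cap S_0$, subtract the entry in which its vertex is off from the entry in which it is on. This cancels exactly the networks in which that vertex is not in $A$. In the remaining networks, $A$ is the whole copy of $U$.

Reordering $A$ and adding edges inside $A$ have no effect on the pairing with $f$. We have therefore obtained a positive integer multiple of $\tM_\rho^\top f$. The projection $\Pi'$ fixes this vector, since $f$ is supported on cliques. Hence $\sum_f\|\tM_\rho^\top f\|^2\le C\kappa\mu+\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Assume $\mathsf P(\theta)$ with $\theta\ge\frac12$. Corollary~\ref{cor:mu} and Lemma~\ref{lem:nu} give $\mu\le C\kappa\mu+\delta$. For small $\kappa$, this means $\mu\le\delta$. By Lemma~\ref{lem:refine}, each shape $\beta$ of treewidth at most $w$ carries a network of cost at most $h_0$. Therefore
\[
|\ip{\Phi}{M_\beta}|\le t^{-h_0}\kappa^{-v(\beta)}\mu\le C_\kappa\kappa^{-v(\beta)}n^{1/8}\big(\log n+n^{\theta-1/2}\big).
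\]
This proves $\mathsf P(\theta-\frac14)$. Starting from $\mathsf P(4d)$, we reach $\mathsf P(\frac14)$ in finitely many steps.
\end{proof}

\section{Application to the clique number}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c$ be small in terms of $d$. Work on the events of~\eqref{eq:value}, Proposition~\ref{prop:approx}, Theorem~\ref{thm:Q}, and Theorem~\ref{thm:cert}. The last is applied with the treewidth bound of the error terms $X_V$, which does not depend on $c$.

Suppose that $\SoS_{2d}(G)\le k=\frac c2\sqrt n$, and let $\Phi$ be the certificate from Lemma~\ref{lem:dual}. By~\eqref{eq:value} and~\eqref{eq:cert},
\[
\ip{\Phi}{\Lambda(y_*)}=-\frac c2+o(1).
\]
On the other hand, each $L_jQ_jL_j^\top$ is positive semidefinite. Theorem~\ref{thm:cert} and the bound $\Tr\Phi\le n^{3d}$ give $|\ip{\Phi}{X_V}|\le C^Vn^{-1/4}$, with $C$ independent of $c$. If $c\le1/(2C)$, Proposition~\ref{prop:approx} yields
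\[
\ip{\Phi}{\Lambda(y_*)}\ge-c^{-2d}n^{-1/4}\sum_Vc^VC^V=-o(1).
\]
This is a contradiction for large $n$. The theorem holds with $c_d=c/2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMP} K.~Ahn, D.~Medarametla, and A.~Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.

\bibitem{AKS} N.~Alon, M.~Krivelevich, and B.~Sudakov. Finding a large hidden clique in a random graph. \emph{Random Structures Algorithms} 13, 1998.

\bibitem{Open} A.~S. Bandeira, D.~Dmitriev, K.~Lucca, P.~Nizi\'c-Nikolac, and A.~R\"odder. Randomstrasse101: Open problems of 2025. arXiv:2603.29571.

\bibitem{BKNPW} A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982.

\bibitem{BLNvH} A.~S. Bandeira, K.~Lucca, P.~Nizi\'c-Nikolac, and R.~van Handel. Matrix chaos inequalities and chaos of combinatorial type. \emph{STOC}, 2025.

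\bibitem{BHKKMP} B.~Barak, S.~B. Hopkins, J.~Kelner, P.~K. Kothari, A.~Moitra, and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{FOCS}, 2016; \emph{SIAM J. Comput.} 48, 2019.

\bibitem{Chu} J.~Chuzhoy. On vertex sparsifiers with Steiner nodes. \emph{STOC}, 2012.

\bibitem{DM} Y.~Deshpande and A.~Montanari. Improved sum-of-squares lower bounds for hidden clique and hidden submatrix problems. \emph{COLT}, 2015.

\bibitem{FK} U.~Feige and R.~Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM J. Comput.} 32, 2003.

\bibitem{FLS} M.~Freedman, L.~Lov\'asz, and A.~Schrijver. Reflection positivity, rank connectivity, and homomorphism of graphs. \emph{J. Amer. Math. Soc.} 20, 2007.

\bibitem{Gaj} J.~Gajarsk\'y et al. Kernelization using structural parameters on sparse graph classes. \emph{J. Comput. System Sci.} 84, 2017.

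\bibitem{HKPRS} S.~B. Hopkins, P.~K. Kothari, A.~Potechin, P.~Raghavendra, and T.~Schramm. On the integrality gap of degree-4 sum of squares for planted clique. \emph{ACM Trans. Algorithms} 14, 2018.

\bibitem{Jer} M.~Jerrum. Large cliques elude the Metropolis process. \emph{Random Structures Algorithms} 3, 1992.

\bibitem{Juh} F.~Juh\'asz. The asymptotic behaviour of Lov\'asz' $\vartheta$ function for random graphs. \emph{Combinatorica} 2, 1982.

\bibitem{KPX} P.~K. Kothari, A.~Potechin, and J.~Xu. Sum-of-squares lower bounds for independent set on ultra-sparse random graphs. \emph{STOC}, 2024.

\bibitem{Kuc} L.~Ku\v{c}era. Expected complexity of graph partitioning problems. \emph{Discrete Appl. Math.} 57, 1995.

\bibitem{MPW} R.~Meka, A.~Potechin, and A.~Wigderson. Sum-of-squares lower bounds for planted clique. \emph{STOC}, 2015.

\bibitem{Pang} S.~Pang. SOS lower bound for exact planted clique. \emph{CCC}, 2021.

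\bibitem{PR} A.~Potechin and G.~Rajendran. Machinery for proving sum-of-squares lower bounds on certification problems. arXiv:2011.04253.

\bibitem{PX} A.~Potechin and J.~Xu. Sharp Lov\'asz-theta bounds on random graphs. arXiv:2609.30064.

\end{thebibliography}

\appendix

\section{A bounded substitute for the exponential}

\begin{lemma}\label{lem:F}
For every $d\ge1$ there is a real trigonometric polynomial $F$ satisfying~\eqref{eq:F} with $\min_{\R}F>0$.
\end{lemma}

\begin{proof}
Let $P_\omega$ be the Taylor polynomial of degree $2d$ at zero of $u\mapsto\exp(\arcsin(\omega u)/\omega)$. As $\omega\to0$, its coefficients converge to those of $\sum_{m\le2d}u^m/m!$. That polynomial is strictly positive on $\R$ and has positive leading coefficient. So $P_\omega$ is strictly positive for small $\omega$.

Put $F(x)=P_\omega(\sin(\omega x)/\omega)$. Then $F(x)=e^x+O(x^{2d+1})$, so $a_m=1$ for $m\le2d$. Also $\sum_l|\phi_l|\le C\omega^{-2d}$. For $m>2d$ this gives $|a_m|\le C\omega^{-2d}(2d\omega)^m$, which is at most $1$ when $\omega$ is small.
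\end{proof}

\end{document}
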